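\documentclass{amsart}
\usepackage{amssymb,amsthm,geometry}
\usepackage{enumerate}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\newcommand{\g}{\mathfrak g}
\newcommand{\kf}{\mathfrak k}
\newcommand{\p}{\mathfrak p}
\newcommand{\tf}{\mathfrak t}
\newcommand{\uf}{\mathfrak u}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Hy}{\mathbf H}

\begin{document}

\title{Volume bounds for orbifold quotients of symmetric spaces in high dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Adeboye, Wang and Wei gave an explicit lower bound for the volume of the orbifold quotients of an irreducible symmetric space $G/K$ of non-compact type. We improve their bound for every $G$, and show that such an orbifold has at least $60^{-\dim G}$ times the volume of the compact dual. For real hyperbolic $n$-orbifolds this replaces $\exp(-\frac14n^2\log n+O(n^2))$ by $\exp(-O(n^2))$.

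A different argument goes much further when the isotropy groups are small. For $n\ge5$, every closed orientable hyperbolic $n$-manifold contains an embedded ball of radius $(100n)^{-14}$. The radii known before decay exponentially in $n$. Closed hyperbolic $n$-manifolds, and closed orientable hyperbolic $n$-orbifolds with isotropy groups of bounded order, have volume at least $\exp(-O(n\log n))$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $G/K$ be an irreducible symmetric space of non-compact type, where $G$ is the identity component of the isometry group and $K$ is the stabilizer of a point. A \emph{lattice} is a discrete subgroup $\Gamma<G$ of finite covolume. The quotient $\Gamma\backslash G/K$ is an \emph{orbifold}, and it is a \emph{manifold} if $\Gamma$ has no torsion. We write $d=\dim G$ and $N=\dim G/K$.

Kazhdan and Margulis \cite{KM} showed that the volumes of these orbifolds are bounded away from zero, and H.~C.~Wang \cite{Wang} made their argument quantitative. Adeboye, Wang and Wei \cite[Theorem 6.1]{AWW} derived from Wang's work an explicit bound for every $G$. The question matters most for the real and complex hyperbolic spaces $\Hy^n$ and $\C\Hy^n$, since all other lattices are arithmetic. For $\Hy^n$ the bound of \cite{AWW} has size $\exp(-\frac14n^2\log n+O(n^2))$. Section~\ref{history} surveys the earlier results.

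Theorem~\ref{MainThm} gives a larger bound for every $G$. Its simplest consequence is
\[
\Vol(\Gamma\backslash G/K)\ \ge\ \binom dN^{-1}30^{-d}\,\Vol(M^*),
\]
where $M^*$ is the compact dual of $G/K$. This removes the factor $\log n$ from the exponent for $\Hy^n$ and $\C\Hy^n$, with no hypothesis on $\Gamma$. The proof follows the plan of \cite{KM} and \cite{Wang}, but replaces the Riemannian ball in $G$ by a much larger convex body built from the operator norm. Operator norms were used as Finsler metrics on compact groups by Grove, Karcher and Ruh \cite{GKR}, and in discreteness criteria by Martin \cite{Martin} and by Friedland and Hersonsky \cite{FH}.

Theorem~\ref{SecondThm} lowers the exponent from $n^2$ to $n\log n$ for closed real hyperbolic orbifolds with isotropy groups of bounded order. For manifolds it produces an embedded ball of radius $(100n)^{-14}$, where the radii of \cite{Martin}, \cite{FH} and \cite{Kel04} decay exponentially. The resulting volume bound has the shape that the Gauss--Bonnet theorem gives in even dimensions. To our knowledge, the best previous bound for closed manifolds of odd dimension was $\exp(-O(n^2))$.

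The proof of Theorem~\ref{SecondThm} uses neither commutators nor the Margulis lemma. We count the elements of small displacement in two ways, as on the geometric side of Selberg's trace formula. If every point were moved very little by some element, then the conjugates of the corresponding cyclic subgroups would supply more such elements than there is room for. The model is the class equation in Jordan's original proof of his theorem on finite linear groups (see \cite{Bre}).

These results fall short of the expected truth. It is conjectured that the minimal volume grows super-exponentially with $n$ \cite{Bel14}, whereas our bounds still tend to zero. We have also not removed the hypothesis on isotropy from Theorem~\ref{SecondThm}.

\section{Symmetric Spaces}\label{Sec:SS}

We use \cite{Hel} as a general reference. The group $G$ has trivial center, and we regard it as a group of automorphisms of its Lie algebra $\g$. Let $\g=\kf\oplus\p$ be the Cartan decomposition, $\theta$ the Cartan involution and $B$ the Killing form. Fix any positive multiple of the inner product $-B(X,\theta Y)$. It defines a left-invariant metric on $G$ and metrics on $K$ and $G/K$, and
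\begin{equation}\label{fibre}
\Vol(\Gamma\backslash G)=\Vol(\Gamma\backslash G/K)\Vol(K).
\end{equation}

The subalgebra $\uf=\kf\oplus i\p$ is a compact real form of $\g^{\C}$. Let $U$ be its adjoint group, which contains $K$, and let $\widetilde U$ be the universal cover of $U$. If $\widetilde K<\widetilde U$ is the connected subgroup with Lie algebra $\kf$, then the \emph{compact dual} is $M^*=\widetilde U/\widetilde K$. We metrize $\widetilde U$ and $M^*$ with the same multiple of $-B$. Since $\widetilde K$ covers $K$,
\begin{equation}\label{dual}
\Vol(\widetilde U)\ge\Vol(M^*)\Vol(K).
\end{equation}

The inner product on $\uf$ extends to a $U$-invariant Hermitian product on $\g^{\C}$. We write $|Z|$ for the corresponding length and $\|\ad Z\|$ for the operator norm. The volume of the unit ball of $\R^n$ is denoted by $\omega_n$.

\section{The Norm $\nu$}\label{Sec:Norm}

For $Z\in\g^{\C}$ define
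\[
\nu(Z)=\inf\Big\{\sum_j|c_j|\,\|\ad X_j\|\ :\ Z=\sum_jc_jX_j,\ c_j\in\C,\ X_j\in\uf\Big\}.
\]
This is a $U$-invariant norm on the complex vector space $\g^{\C}$. It satisfies $\nu(Z)\ge\|\ad Z\|$, with equality on $\uf$ and on $i\uf$, and hence on $\kf$ and on $\p$. The map $\exp$ is injective on $\{Z\in\g:\|\ad Z\|<\pi\}$, because there $\ad Z$ is the principal logarithm of the automorphism $\exp Z$.

\begin{lemma}\label{bracket}
For all $Z,Z'\in\g^{\C}$ we have $\nu([Z,Z'])\le\nu(Z)\nu(Z')$.
\end{lemma}

\begin{proof}
By bilinearity and the definition of $\nu$, it is enough to treat $X,Y\in\uf$. Let $\alpha$ be a real linear functional on $\uf$ of dual norm one, and let $h(t)=\alpha(e^{t\ad X}Y)$. Then $h$ is a finite linear combination of exponentials $e^{i\lambda t}$ with $|\lambda|\le\nu(X)$, and $|h|\le\nu(Y)$ on $\R$. Bernstein's inequality \cite[Chapter 11]{Boas} states that an entire function of exponential type $\tau$ satisfies $\sup_{\R}|h'|\le\tau\sup_{\R}|h|$. Hence $|\alpha([X,Y])|=|h'(0)|\le\nu(X)\nu(Y)$.
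\end{proof}

The \emph{$\nu$-length} of a piecewise smooth path $g(t)$ in $G$ is $\int\nu(g^{-1}g')\,dt$. It is invariant under left translation. Put
\[
\Psi(t)=\int_0^t\Big(2-\frac{e^\tau-1}{\tau}\Big)d\tau .
\]
This function is increasing and concave on $[0,\frac12]$, and $\Psi(\frac12)=0.42984\ldots$.

\begin{lemma}\label{path}
If $g\in G$ is joined to the identity by a path of $\nu$-length $\lambda<\Psi(\frac12)$, then $g=\exp Z$ with $\nu(Z)<\frac12$ and $\Psi(\nu(Z))\le\lambda$.
\end{lemma}

\begin{proof}
Write the path as $\exp Z(t)$ for as long as $\nu(Z(t))<\frac12$. Then
\[
g^{-1}g'=\frac{1-e^{-\ad Z}}{\ad Z}\,Z'.
\]
Expanding the series and using Lemma~\ref{bracket} gives $\nu(g^{-1}g')\ge\Psi'(\nu(Z))\,\nu(Z')$. Hence $\Psi(\nu(Z(t)))\le\lambda$. So $Z(t)$ stays in a compact subset of $\{\nu<\frac12\}$, where $\exp$ is a local diffeomorphism, and the lift extends to the whole path.
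\end{proof}

\begin{lemma}\label{commutator}
Let $X,Y\in\g$ satisfy $\nu(X),\nu(Y)\le t\le\frac12$. Then the commutator of $\exp X$ and $\exp Y$ equals $\exp Z$ with $\nu(Z)\le0.98\,t$.
\end{lemma}

\begin{proof}
Let $Y'=e^{\ad X}Y$, so that $\nu(Y'-Y)\le t(e^t-1)$. The path $g(\tau)=\exp(\tau Y')\exp(-\tau Y)$, $0\le\tau\le1$, ends at the commutator, and $g^{-1}g'=e^{\tau\ad Y}(Y'-Y)$. Its $\nu$-length is therefore at most $(e^t-1)^2$. The ratio $(e^t-1)^2/\Psi(t)$ increases with $t$, and $(e^{1/2}-1)^2=0.42083\ldots<0.98\,\Psi(\frac12)$. By concavity, $(e^t-1)^2\le0.98\,\Psi(t)\le\Psi(0.98\,t)$. Now apply Lemma~\ref{path}.
\end{proof}

\section{A Zassenhaus Neighborhood}\label{Sec:Zass}

In this section we prove the Kazhdan--Margulis theorem for the norm $\nu$, with a radius that does not depend on $G$. To gain strict convexity we perturb the norm. For $\eta>0$ let $\nu_\eta(Z)=\nu(Z)+\eta|Z|$, and for $Z\in\g$ define a function on $G/K$ by
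\[
f_Z(gK)=\nu_\eta(\Ad_{g^{-1}}Z).
\]

\begin{lemma}\label{convex}
If $Z\ne0$, then $f_Z$ is convex along geodesics and is not constant on any non-empty open set.
\end{lemma}

\begin{proof}
After conjugating $Z$ we may work with geodesics through $eK$. For $Y\in\p$ the function $\zeta\mapsto\nu(e^{\zeta\ad Y}Z)$ is subharmonic on $\C$. It does not depend on $\operatorname{Im}\zeta$, since $iY\in\uf$, so it is convex on $\R$. Next, let $Z=\sum Z_\lambda$ be the decomposition into eigenvectors of $\ad Y$. The function $|e^{t\ad Y}Z|=(\sum e^{2\lambda t}|Z_\lambda|^2)^{1/2}$ is strictly convex unless $[Y,Z]=0$. So if $f_Z$ is constant near $eK$, then $Z$ commutes with $\p$. As $\p$ generates $\g$, this forces $Z=0$.
\end{proof}

\begin{lemma}\label{expand}
Let $Z_1,\dots,Z_k$ be commuting non-zero elements of $\g$, and let $x\in G/K$. Every neighborhood of $x$ contains a point $x'$ with $f_{Z_i}(x')>f_{Z_i}(x)$ for all $i$.
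\end{lemma}

\begin{proof}
We first show that the $f_{Z_i}$ approach their infima along a common path. The semisimple parts $S_i$ of the $Z_i$ lie in a Cartan subalgebra of $\g$, which we may assume to be $\theta$-stable after a conjugation. Then $S_i\in\tf^{\C}$ for a maximal abelian subalgebra $\tf$ of $\uf$. The nilpotent parts commute with each other and lie in the centralizer $\mathfrak z$ of the $S_i$, which is reductive. Hence they lie in the nilradical of a minimal parabolic subalgebra of $[\mathfrak z,\mathfrak z]$. It follows that for some $H\in\mathfrak z$ we have $e^{t\ad H}Z_i\to S_i$ for all $i$ as $t\to\infty$. Along the corresponding path, $f_{Z_i}\to\nu_\eta(S_i)$.

Conversely, any conjugate of $Z_i$ can be moved by $U$ into a fixed Borel subalgebra containing $\tf^{\C}$. Its $\tf^{\C}$-component is then conjugate to $S_i$ under the Weyl group, and hence under $U$. That component is the average over the torus $\exp\tf$, and averaging does not increase $\nu_\eta$. Thus $\inf f_{Z_i}=\nu_\eta(S_i)$.

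Call $i$ \emph{minimal} if $f_{Z_i}(x)=\inf f_{Z_i}$. By the above, there is a non-empty open set $O$ on which $f_{Z_i}<f_{Z_i}(x)$ for all non-minimal $i$. Prolong the geodesics from $O$ to $x$ beyond $x$. They fill an open cone with vertex $x$, on which $f_{Z_i}>f_{Z_i}(x)$ for these $i$ by convexity. For minimal $i$, the set $\{f_{Z_i}\le f_{Z_i}(x)\}$ is closed and nowhere dense by Lemma~\ref{convex}. Choose $x'$ in the cone, close to $x$ and outside these sets.
\end{proof}

\begin{prop}\label{KMprop}
Let $\Gamma<G$ be a lattice and let $t<\frac12$. Some conjugate of $\Gamma$ contains no element $\exp Z$ with $0<\nu(Z)\le t$.
\end{prop}

\begin{proof}
Choose $\eta$ so small that $\nu_\eta\le\kappa\nu$, where $0.98\,\kappa<1$ and $\kappa t\le\frac12$. Define
\[
\phi(x)=\min\big(\{1\}\cup\{f_Z(x):Z\ne0,\ \exp Z\in\Gamma\}\big).
\]
By discreteness, only finitely many such $Z$ satisfy $f_Z\le1$ somewhere on a given compact set. Hence $\phi$ is positive and continuous, and it is $\Gamma$-invariant. For $c>0$, the points of $\Gamma\backslash G$ lying over $\{\phi\ge c\}$ are the centers of embedded balls of a fixed radius. They form a compact set because the volume is finite. So $\phi$ attains its maximum, and after conjugating $\Gamma$ we may assume that it does so at $x=eK$.

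Suppose that $\phi(x)\le\frac12$, and let $Z_1,\dots,Z_k$ be the vectors that realize $\phi(x)$. By Lemma~\ref{commutator}, the commutator of $\exp Z_i$ and $\exp Z_j$ is $\exp Z$ with $\nu_\eta(Z)\le0.98\,\kappa\phi(x)<\phi(x)$. Hence $Z=0$. So the elements $\exp Z_i$ commute, and so do their logarithms $Z_i$. Lemma~\ref{expand} now gives a nearby point where $\phi$ is larger, which is a contradiction. Therefore $\phi(x)>\frac12$, and every $Z\ne0$ with $\exp Z\in\Gamma$ has $\nu(Z)>1/(2\kappa)\ge t$.
\end{proof}

\section{Counting Loxodromic Elements}\label{Sec:Count}

In this section $n\ge5$, the space $\Hy^n$ has curvature $-1$, and $\Gamma$ is a cocompact lattice in ${\rm SO}_0(n,1)$ whose finite subgroups have order at most $J$. Let $Q=\Gamma\backslash\Hy^n$. Every element of $\Gamma$ either has finite order or is \emph{loxodromic}, meaning that it translates along a unique geodesic, its axis. All balls are closed.

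We use two systems of coordinates on the hyperboloid model. In coordinates \emph{centered at a point} we write $x=(\sqrt{1+|v|^2},v)$ with $v\in\R^n$. The distance to the center is $\operatorname{arsinh}|v|$, and the volume element is $dv/\sqrt{1+|v|^2}$. A ball of radius $R$ has volume between $\omega_nR^n$ and $\omega_n\sinh^nR$.

In coordinates \emph{adapted to a geodesic} we write $x=(\sqrt{1+|y|^2}\cosh u,\sqrt{1+|y|^2}\sinh u,y)$ with $u\in\R$ and $y\in\R^{n-1}$. The metric is
\begin{equation}\label{metric}
(1+|y|^2)\,du^2+|dy|^2-\frac{\langle y,dy\rangle^2}{1+|y|^2},
\end{equation}
and the volume element is $du\,dy$.

Put $D_\gamma(x)=2\sinh(\frac12\dist(x,\gamma x))$, which is at least $\dist(x,\gamma x)$. A loxodromic element with axis $\{y=0\}$ acts by $(u,y)\mapsto(u+\ell_\gamma,m_\gamma y)$ with $m_\gamma\in{\rm SO}(n-1)$, and
\begin{equation}\label{disp}
D_\gamma(u,y)^2=4\sinh^2(\ell_\gamma/2)\,(1+|y|^2)+|y-m_\gamma y|^2 .
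\end{equation}
Let $\mathcal N(x,s)$ be the number of loxodromic $\gamma\in\Gamma$ with $D_\gamma(x)\le s$. It descends to a function on $Q$, and we set $I(s)=\int_Q\mathcal N(x,s)\,dx$.

\subsection{Upper bounds}

\begin{lemma}\label{upper}
\begin{enumerate}[(a)]
\item If $0<s\le S$, then $I(s)\le(s/S)^{n-1}I(S)$.
\item If $\Omega\subset Q$ is a ball of radius $t$, then $\int_\Omega\mathcal N(x,S)\,dx\le\omega_n\sinh^n(S+t)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Unfolding the integral gives $I(s)=\sum_{[\gamma]}\Vol(\Gamma_\gamma\backslash\{D_\gamma\le s\})$. The sum runs over the loxodromic conjugacy classes, and $\Gamma_\gamma$ is the centralizer. In coordinates adapted to the axis of $\gamma$, the dilation $(u,y)\mapsto(u,Sy/s)$ commutes with $\Gamma_\gamma$ and multiplies volume by $(S/s)^{n-1}$. By \eqref{disp} it maps $\{D_\gamma\le s\}$ into $\{D_\gamma\le S\}$.

(b) Choose a measurable subset $\Phi$ of a ball $B(x_0,t)\subset\Hy^n$ that maps bijectively onto $\Omega$. The sets $\gamma\{x\in\Phi:D_\gamma(x)\le S\}$ lie in $B(x_0,S+t)$ and are disjoint up to measure zero. The integral is the sum of their volumes.
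\end{proof}

\subsection{A local lower bound}

Fix the constants
\[
L=\frac1{4n^2},\quad T=1.1\sqrt n\,L,\quad \delta=\frac1{J(300n)^3},\quad s=\delta L,\quad \sigma=\frac s{\sqrt n},\quad r=\frac1{J^5(100n)^{14}},
\]
and put $\rho=1-\delta$.

\begin{prop}\label{lower}
Suppose that a loxodromic element $z\in\Gamma$ moves $x\in\Hy^n$ by at most $2r$. Let $\Omega\subset Q$ be the ball of radius $T$ about the image of $x$. Then
\[
\int_\Omega\mathcal N(x',s)\,dx'\ \ge\ 7n^{3/2}\delta^{-1}\omega_ns^n .
\]
\end{prop}

\begin{proof}
Let $E<\Gamma$ be the stabilizer of the axis of $z$. Let $\Lambda<E$ be the cyclic group generated by a loxodromic element of least translation length. The pointwise stabilizer of the axis has order at most $J$. So $\Lambda$ has index at most $J$ in the subgroup of $E$ that preserves the direction of the axis, and index at most $2J$ in $E$. Replacing $z$ by a power with exponent at most $J$, we may assume that $z\in\Lambda\setminus\{1\}$ and $D_z(x)\le3Jr$.

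Use coordinates adapted to the axis, with $x=(0,y)$. Split $\R^{n-1}$ orthogonally into $\lfloor(n-1)/2\rfloor$ planes, on which $\Lambda$ acts by characters $\lambda_j=e^{i\varphi_j}$, and at most one fixed line. Let $y_j$ be the component of $y$ in the $j$-th plane.

\smallskip\noindent\emph{Step 1: a new base point.}
Let $\mathcal I$ consist of the indices with $|y_j|>L$, together with at most two \emph{extra} indices chosen so that $f=|\mathcal I|\ge2$. This is possible because $n\ge5$. Define $y'$ by modifying $y$ as follows. For an extra index, replace $y_j$ by a nearest vector of length $L$. For $j\notin\mathcal I$, replace $y_j$ by $0$.

Let $x_1=(0,y')$. By \eqref{metric}, $\dist(x,x_1)\le|y-y'|\le L\sqrt{(n-1)/2}$, so $B(x_1,L)\subset B(x,T)$. Put
\[
w(\gamma)=\Vol\{x'\in B(x_1,L):D_\gamma(x')\le s\},\qquad \mu=\#\{h\in E:\dist(x_1,hx_1)\le2L\}.
\]
We claim that
\begin{equation}\label{class}
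\int_\Omega\mathcal N(x',s)\,dx'\ \ge\ \frac1\mu\sum_{\gamma\in\Lambda\setminus\{1\}}w(\gamma).
\end{equation}
Fix $x'$ with trivial stabilizer. Consider the pairs $(g,\gamma)\in\Gamma\times(\Lambda\setminus\{1\})$ with $gx'\in B(x_1,L)$ and $D_\gamma(gx')\le s$. Their number is a function of the image of $x'$ in $Q$, and its integral over $\Omega$ is $\sum w(\gamma)$. Each pair yields an element $g^{-1}\gamma g$ that is counted by $\mathcal N(x',s)$. If $(g,\gamma)$ and $(g',\gamma')$ yield the same element, then $h=g'g^{-1}$ conjugates $\gamma$ to $\gamma'$. So $h$ lies in $E$, and it moves $x_1$ by at most $2L$. Each element therefore comes from at most $\mu$ pairs, which proves \eqref{class}.

\smallskip\noindent\emph{Step 2: a large subset of $\Lambda$ with small diameter.}
Let $\mathcal A\subset\Lambda$ be a largest subset such that $\dist(ax_1,bx_1)\le\sigma$ for all $a,b\in\mathcal A$, and let $q=|\mathcal A|$. We give two lower bounds for $q$. For $\gamma\in\Lambda$ put
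\[
\xi(\gamma)=\Big(\ell_\gamma\sqrt{1+|y'|^2},\ \big(|y'_j|\,\varphi_j(\gamma)\big)_{j\in\mathcal I}\Big)\in\R^{f+1}.
\]
By \eqref{metric}, $\dist(ax_1,bx_1)\le|\xi(a)-\xi(b)|$ for any choice of real values of the angles. With the angles chosen in $(-\pi,\pi]$, formula \eqref{disp} gives $|\xi(\gamma)|\le\frac\pi2D_\gamma(x_1)$.

Among the $\mu$ elements counted in Step 1, at least $\mu/(2J)$ lie in one left coset of $\Lambda$. Hence at least $\mu/(2J)$ elements of $\Lambda$ move $x_1$ by at most $4L$, and these have $|\xi|\le6.3L$. A ball of radius $6.3L$ in $\R^{f+1}$ is covered by at most $(1+25.2L/\sigma)^{f+1}\le(26L/\sigma)^{f+1}$ balls of radius $\sigma/2$. Therefore
\begin{equation}\label{q1}
q\ \ge\ \frac{\mu}{2J}\Big(\frac{\delta}{26\sqrt n}\Big)^{f+1}.
\end{equation}

Next consider the powers $z^i$ with $0\le i\le\sigma/(9Jr)$. Since $1+|y'|^2\le2(1+|y|^2)$, the coordinates of $\xi(z)$ other than the extra ones form a vector of length at most $\frac\pi2D_z(x)\le5Jr$. Taking $i\varphi_j(z)$ as the angles of $z^i$, any two of these powers differ by at most $5\sigma/9$ in those coordinates. For each extra index, cut the circle of radius $L$ into at most $13L/\sigma$ arcs of length at most $\sigma/2$. The powers that fall in the same arcs move $x_1$ to points at mutual distance at most $\sigma$. Hence
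\begin{equation}\label{q2}
q\ \ge\ \frac{\sigma}{9Jr}\Big(\frac{\sigma}{13L}\Big)^2=\frac{\delta^3}{6084\,n^{7/2}Jr}\ \ge\ 80Jn^{3/2}\ \ge\ 1+n\log_2(1/\delta).
\end{equation}

\smallskip\noindent\emph{Step 3: the volume $w(\gamma)$.}
Let $\gamma\in\Lambda\setminus\{1\}$ satisfy $t=\dist(x_1,\gamma x_1)\le\sigma$. We show that
\begin{equation}\label{wbound}
w(\gamma)\ \ge\ \frac{\omega_ns^n}{21\,\delta\det(1-\rho m_\gamma)}.
\end{equation}
Use coordinates centered at $x_1$. Write $\gamma=\tau k$, where $k\in{\rm SO}(n)$ fixes $x_1$ and $\tau$ is the transvection of length $t$ in the direction of a unit vector $e$. For $x'=(v_0,v)$ with $v_0=\sqrt{1+|v|^2}$, a direct computation gives
\[
D_\gamma(x')^2=|v-kv|^2+2(\cosh t-1)\big(v_0^2-\langle kv,e\rangle\langle v,e\rangle\big)+2v_0\sinh t\,\langle kv-v,e\rangle .
\]
Consider the ellipsoid $\mathcal E=\{v:|v-\rho kv|^2\le(1-3/n)s^2\}$. Since
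\begin{equation}\label{identity}
|v-\rho kv|^2=\rho|v-kv|^2+\delta^2|v|^2,
\end{equation}
its points satisfy $|v|\le L$ and $|v-kv|^2\le(1-2/n)s^2$. On $\mathcal E$ the second term in the formula for $D_\gamma^2$ is at most $2\sigma^2=2s^2/n$. The third term is odd in $v$, so it is non-positive on at least half of $\mathcal E$. There $D_\gamma\le s$. As $(1-3/n)^{n/2}\ge0.101$, we obtain
\[
w(\gamma)\ \ge\ \frac{0.101\,\omega_ns^n}{2\sqrt{1+L^2}\,\det_{\R^n}(1-\rho k)}\ \ge\ \frac{0.05\,\omega_ns^n}{\det_{\R^n}(1-\rho k)}.
\]

Now regard $\gamma$ and $k$ as matrices acting on $\R^{n+1}$. Their difference $(\tau-1)k$ has rank at most $2$ and norm at most $2\sigma$, while $\|(1-\rho k)^{-1}\|\le1/\delta$. Hence
\[
|\det(1-\rho\gamma)|\ \ge\ (1-2\sigma/\delta)^2\,{\det}_{\R^{n+1}}(1-\rho k)\ \ge\ 0.98\,\delta\,{\det}_{\R^n}(1-\rho k).
\]
On the other hand, the eigenvalues of $\gamma$ are $e^{\pm\ell_\gamma}$ and those of $m_\gamma$, and $|\ell_\gamma|\le\sigma\le\delta$. So
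\[
|\det(1-\rho\gamma)|=\big|\delta^2-2\rho(\cosh\ell_\gamma-1)\big|\det(1-\rho m_\gamma)\ \le\ \delta^2\det(1-\rho m_\gamma).
\]
Combining the last three displays gives \eqref{wbound}.

\smallskip\noindent\emph{Step 4: averaging.}
Apply \eqref{wbound} to $\gamma=a^{-1}b$, where $(a,b)$ runs over the ordered pairs of distinct elements of $\mathcal A$. We have $\det(1-\rho m_\gamma)\le\prod_j|1-\rho\lambda_j(\gamma)|^2$.

If $j\in\mathcal I$, then \eqref{disp} gives $L|1-\lambda_j(\gamma)|\le D_\gamma(x_1)\le1.01\,\sigma$. By \eqref{identity} in the $j$-th plane, $|1-\rho\lambda_j(\gamma)|^2\le\delta^2(1+1.1/n)$. The product of these $f$ factors is at most $2\delta^{2f}$.

The other factors are controlled on average. For each $j$,
\[
\sum_{a,b\in\mathcal A}\log|1-\rho\lambda_j(a^{-1}b)|=-\sum_{i\ge1}\frac{\rho^i}{i}\Big|\sum_{a\in\mathcal A}\lambda_j(a)^i\Big|^2\ \le\ 0 .
\]
The diagonal terms contribute $q\log\delta$. So the geometric mean of $|1-\rho\lambda_j(a^{-1}b)|$ over the pairs $a\ne b$ is at most $\delta^{-1/(q-1)}$. By \eqref{q2}, the geometric mean of $\prod_{j\notin\mathcal I}|1-\rho\lambda_j(a^{-1}b)|^2$ is at most $\delta^{-n/(q-1)}\le2$.

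Thus the geometric mean of $w(a^{-1}b)$ is at least $\omega_ns^n/(84\,\delta^{2f+1})$, and so is the arithmetic mean. Each $\gamma$ arises from at most $q$ of the $q(q-1)$ pairs. Therefore
\[
\sum_{\gamma\in\Lambda\setminus\{1\}}w(\gamma)\ \ge\ \frac{(q-1)\,\omega_ns^n}{84\,\delta^{2f+1}}\ \ge\ \frac{q\,\omega_ns^n}{100\,\delta^{2f+1}} .
\]
We now use \eqref{class} and \eqref{q1}, together with $f\ge2$ and $26\sqrt n\,\delta<1$:
\[
\int_\Omega\mathcal N(x',s)\,dx'\ \ge\ \frac{\omega_ns^n}{5200J\sqrt n}\,(26\sqrt n\,\delta)^{-f}\ \ge\ \frac{\omega_ns^n}{3515200\,Jn^{3/2}\delta^2}.
\]
Since $1/(J\delta)=27\cdot10^6n^3$, the right side exceeds $7n^{3/2}\delta^{-1}\omega_ns^n$.
\end{proof}

\subsection{Comparison of the bounds}

\begin{theorem}\label{point}
There is a point of $\Hy^n$ that is moved by more than $2r=2J^{-5}(100n)^{-14}$ by every element of infinite order in $\Gamma$.
\end{theorem}

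\begin{proof}
Suppose not. Choose a maximal set of points of $Q$ at mutual distances greater than $2T$, and let $P$ be its cardinality. The balls of radius $T$ about these points are disjoint, so Proposition~\ref{lower} gives
\[
I(s)\ \ge\ 7P\,n^{3/2}\delta^{-1}\omega_ns^n .
\]
The balls of radius $2T$ cover $Q$. Let $S=2nT$ and $R=S+2T$, so that $R\le0.66/\sqrt n$. By Lemma~\ref{upper}(b),
\[
I(S)\ \le\ P\omega_n\sinh^nR\ \le\ P\omega_nS^n(1+1/n)^ne^{nR^2/6}\ \le\ 3P\omega_nS^n .
\]
Since $S/s=2.2\,n^{3/2}\delta^{-1}$, Lemma~\ref{upper}(a) gives $I(s)\le6.6P\,n^{3/2}\delta^{-1}\omega_ns^n$. This is a contradiction.
\end{proof}

\section{Orbifold Volume Bounds}\label{Sec:Volume}

We begin with the bound for all lattices. Let $\mathcal B=\{Z\in\g:\nu(Z)\le1\}$. Its sections $\mathcal B_\kf=\mathcal B\cap\kf$ and $\mathcal B_\p=\mathcal B\cap\p$ are the unit balls for the norm $\|\ad Z\|$. Volumes of these bodies are Euclidean volumes.

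\begin{theorem}\label{MainThm}
Let $G/K$ be an irreducible symmetric space of non-compact type, with $d=\dim G$ and $N=\dim G/K$, and let $M^*$ be its compact dual. For every lattice $\Gamma<G$,
\begin{align*}
\Vol(\Gamma\backslash G/K)\ &\ge\ 0.213^d\,\frac{\Vol(\mathcal B)}{\Vol(K)}\ \ge\ \binom dN^{-1}0.213^d\,\frac{\Vol(\mathcal B_\kf)\Vol(\mathcal B_\p)}{\Vol(K)}\\
&\ge\ \binom dN^{-1}30^{-d}\,\Vol(M^*)\ \ge\ 60^{-d}\,\Vol(M^*).
\end{align*}
\end{theorem}

\begin{proof}
Choose $t<\frac12$ with $\Psi(t)>0.428$, and conjugate $\Gamma$ as in Proposition~\ref{KMprop}. Let $W=\exp(0.214\,\mathcal B)$. For $g,g'\in W$, the element $g'g^{-1}$ is joined to the identity by a path of $\nu$-length at most $0.428$. By Lemma~\ref{path} it equals $\exp Z$ with $\nu(Z)\le t$, so it lies in $\Gamma$ only if it is trivial. Thus $W$ injects into $\Gamma\backslash G$.

The Jacobian of $\exp$ at $Z$ is $\prod|\sinh(\lambda/2)/(\lambda/2)|$, where $\lambda$ runs over the eigenvalues of $\ad Z$. The product formula for $\sinh$ gives $|\sinh\zeta/\zeta|\ge\sin|\zeta|/|\zeta|$ for $|\zeta|<\pi$. Hence
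\[
\Vol(W)\ge(2\sin0.107)^d\Vol(\mathcal B)\ge0.213^d\Vol(\mathcal B).
\]
The first inequality follows from \eqref{fibre}.

The second inequality holds because $\mathcal B$ contains the convex hull of $\mathcal B_\kf\cup\mathcal B_\p$, whose volume is $\binom dN^{-1}\Vol(\mathcal B_\kf)\Vol(\mathcal B_\p)$.

For the third, let $\mathcal B_\uf=\{X\in\uf:\|\ad X\|\le1\}$. It is invariant under $\theta$, so it is contained in $\mathcal B_\kf\times i\mathcal B_\p$. The geodesic $\exp(tX)$ in $\widetilde U$ has a conjugate point at $t=2\pi/\|\ad X\|$ and does not minimize beyond it. So $\exp$ maps $2\pi\mathcal B_\uf$ onto $\widetilde U$, and its Jacobian is at most $1$. By \eqref{dual},
\[
\Vol(\mathcal B_\kf)\Vol(\mathcal B_\p)\ \ge\ (2\pi)^{-d}\Vol(\widetilde U)\ \ge\ (2\pi)^{-d}\Vol(M^*)\Vol(K).
\]
Finally, $2\pi/0.213<30$ and $\binom dN\le2^d$.
\end{proof}

\begin{remark}
The first bound in Theorem~\ref{MainThm} exceeds that of \cite[Theorem 6.1]{AWW} for every $G$, by a factor of at least $1.07^d$. To see this, let $C_1$ and $C_2$ be the maxima of $\|\ad X\|$ on the unit spheres of $\p$ and $\kf$. Then $\mathcal B$ contains the Euclidean ball of radius $(C_1^2+C_2^2)^{-1/2}$. The bound of \cite{AWW} is at most $\omega_dr_0^d/\Vol(K)$, where $(C_1,C_2,r_0)$ is $(\sqrt2,\sqrt2,0.098)$ or $(1,\sqrt2,0.114)$ in their normalization. In both cases $r_0(C_1^2+C_2^2)^{1/2}<0.198$.
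\end{remark}

To turn Theorem~\ref{point} into a volume bound in the presence of torsion, we need an effective form of the classical trace argument for periodic linear groups.

\begin{lemma}\label{schur}
Let $p$ be a prime, and let $\Sigma\subset{\rm GL}_m(\C)$ be a finite symmetric set containing the identity. Put $b=2m^{2p}$. If every element of $\Sigma^b$ has finite order prime to $p$, then all eigenvalues of all elements of $\langle\Sigma\rangle$ are roots of unity.
\end{lemma}

\begin{proof}
In any representation, the linear spans of the sets $\Sigma^i$ increase strictly until they reach the span of the group. Apply this to the direct sum of two representations of dimension at most $m^p$. It shows that a linear relation among their matrix entries holds on $\langle\Sigma\rangle$ as soon as it holds on $\Sigma^b$.

Choose a field automorphism $\alpha$ of $\C$ that raises every root of unity of order prime to $p$ to the $p$-th power. Choose $e\ge1$ such that $\alpha^e$ fixes the eigenvalues of the elements of $\Sigma^b$. The relations $\tr(g^p)=\tr\alpha(g)$ and $\tr\alpha^e(g)=\tr g$ hold on $\Sigma^b$. They are of the kind just described, because $\tr(g^p)$ is linear in $g^{\otimes p}$. Hence they hold on $\langle\Sigma\rangle$, and so does $\tr(g^{p^e})=\tr g$. Applying this to all powers of $g$ shows that $\lambda\mapsto\lambda^{p^e}$ permutes the eigenvalues of $g$.
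\end{proof}

\begin{theorem}\label{SecondThm}
Let $n\ge5$, and let $Q=\Gamma\backslash\Hy^n$ be a closed orientable hyperbolic orbifold.
\begin{enumerate}[(i)]
\item If $Q$ is a manifold, then it contains an embedded ball of radius $(100n)^{-14}$. In particular,
\[
\Vol(Q)\ \ge\ \omega_n(100n)^{-14n}.
\]
\item Suppose that the isotropy groups of $Q$ have order at most $J$, and let $p$ be a prime that divides none of their orders. Then
\[
\Vol(Q)\ \ge\ \frac{\omega_n}{J}\Big(2(n+1)^{2p}\,J^5(100n)^{14}\Big)^{-n}.
\]
One can always take $p\le2J$, so $\Vol(Q)\ge\exp(-CJn\log n)$ for an absolute constant $C$.
\end{enumerate}
\end{theorem}

\begin{proof}
Part (i) is the case $J=1$ of Theorem~\ref{point}.

For (ii), note that every finite subgroup of $\Gamma$ fixes a point, and so has order at most $J$ and prime to $p$. Let $x$ be the point given by Theorem~\ref{point}, and put $b=2(n+1)^{2p}$. Let $\Sigma$ be the set of elements of $\Gamma$ that move $x$ by at most $2r/b$. The elements of $\Sigma^b$ move $x$ by at most $2r$, so they have finite order. By Lemma~\ref{schur}, the group $\langle\Sigma\rangle$ contains no loxodromic element. It is thus a finitely generated periodic linear group, and such a group is finite by Schur's theorem. Hence $|\Sigma|\le J$, and the ball $B(x,r/b)$ maps to $Q$ with multiplicity at most $J$. The last assertion follows from Bertrand's postulate.
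\end{proof}

We now specialize Theorem~\ref{MainThm} to the two families where non-arithmetic lattices can occur. As in \cite{AWW}, the metric is scaled to have Ricci curvature $-(N-1)$.

\subsection*{Hyperbolic Space: $\Hy^n$}
Here $d=n(n+1)/2$ and $M^*$ is the unit sphere $S^n$. So
\[
\Vol(\Gamma\backslash\Hy^n)\ \ge\ \binom{n(n+1)/2}{n}^{-1}30^{-n(n+1)/2}\,\Vol(S^n).
\]
The logarithm of the right side is $-\frac12n^2\log30+O(n\log n)$, compared with $-\frac14n^2\log n+O(n^2)$ in \cite{AWW}.

\begin{remark}
In small dimensions the second bound of Theorem~\ref{MainThm} is preferable. For $n=4$, the body $\mathcal B_\p$ is the unit ball of $\R^4$, the body $\mathcal B_\kf$ is a product of two $3$-balls of radius $1/\sqrt2$, and $\Vol(K)=16\pi^4$. This gives $\Vol(\Gamma\backslash\Hy^4)\ge0.213^{10}/30240>6.3\times10^{-12}$. The value in \cite{AWW} is about $5.9\times10^{-13}$.
\end{remark}

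\subsection*{Complex Hyperbolic Space: $\C\Hy^n$}
Here $d=n^2+2n$ and $M^*$ is complex projective space. So
\[
\Vol(\Gamma\backslash\C\Hy^n)\ \ge\ \binom{n^2+2n}{2n}^{-1}30^{-(n^2+2n)}\Big(\frac{2n+2}{2n-1}\Big)^n\frac{\pi^n}{n!}.
\]
The logarithm of the right side is $-n^2\log30+O(n\log n)$, compared with $-\frac12n^2\log n+O(n^2)$ in \cite{AWW}.

\section{History}\label{history}

\subsection*{Lower Bounds}
Martin \cite{Martin} found an explicit ball in every hyperbolic $n$-manifold. Its radius was improved by Friedland and Hersonsky \cite{FH} and by Kellerhals \cite{Kel04}. These radii decay exponentially, and give volume bounds of the form $\exp(-O(n^2))$. Adeboye \cite{Ade} treated orbifolds, with a bound that depends on the largest order of a torsion element. Explicit bounds that depend only on the dimension were obtained by Adeboye and Wei \cite{AW12,AW14}, and were sharpened and extended in \cite{AWW}.

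Bounds of the form $\exp(-O(n\log n))$ were known for manifolds of even dimension, by the Gauss--Bonnet theorem, and for cusped manifolds, by work of Kellerhals \cite{Kel98}. Theorem~\ref{SecondThm}, applied to the orientation cover if necessary, supplies the remaining case of closed manifolds of odd dimension.

\subsection*{Arithmetic Orbifolds}
The smallest hyperbolic $2$-orbifold was found by Siegel, and the smallest $3$-orbifold by Gehring, Marshall and Martin (see \cite{Bel14}). For spaces other than $\Hy^n$ and $\C\Hy^n$, all lattices are arithmetic by theorems of Margulis, Corlette, and Gromov and Schoen. Prasad's volume formula \cite{Pra} then gives far more than Theorem~\ref{MainThm}. It has been used to find the exact minimum for ${\rm Sp}(n,1)$ \cite{EK}, for ${\rm SL}_n(\R)$ \cite{Thi} and for the symplectic groups \cite{DHK}.

\subsection*{Open Problems}
The smallest arithmetic hyperbolic $n$-orbifolds were determined by Belolipetsky and Emery (see \cite{Bel14}). Their volume is $\exp(\frac14n^2\log n+O(n^2))$, and they are conjectured to be minimal among all hyperbolic $n$-orbifolds. Our methods do not give even a positive lower bound independent of $n$.

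Belolipetsky \cite{Bel14} also suggested that the Margulis constant of $\Hy^n$ should decay only polynomially. Theorem~\ref{point} gives a polynomial bound at one point of each closed manifold, but it does not bound the Margulis constant. A bound $\exp(-O(n\log n))$ for all orbifolds would require removing both the loss of a power of $J$ in Proposition~\ref{lower} and the exponential dependence on $p$ in Lemma~\ref{schur}.

\end{document}
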